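# The quasi-isometry problem for closed 3-manifold groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether two closed 3-manifolds have quasi-isometric fundamental groups. The quasi-isometric classification of 3-manifold groups, left open by Behrstock and Neumann in the presence of arithmetic pieces, therefore has no effective solution. We also answer their commensurability question: two non-geometric 3-manifolds with only hyperbolic pieces, not all arithmetic, have quasi-isometric groups only if they have a common finite cover.

## 1. Introduction

### Previous results

Kapovich and Leeb [KL] proved that quasi-isometries preserve the geometric decomposition of a Haken manifold. Schwartz [Sc] proved that on a hyperbolic piece they are close to commensurations.

Behrstock and Neumann classified graph manifold groups up to quasi-isometry [BN1]. They then classified, by finite labelled graphs, the non-geometric manifolds in which every component of the complement of the Seifert pieces contains a non-arithmetic piece [BN2]. This left two problems open:

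1. Complete the classification.
2. Decide whether NAH-manifolds with quasi-isometric groups are commensurable.

Here an *NAH-manifold* is a compact orientable irreducible non-geometric 3-manifold, with empty or toral boundary, whose pieces are all hyperbolic and not all arithmetic. The second statement is obtained in [BN2] when the classifying graph is a tree with manifold labels, assuming a covering conjecture that now follows from Wise's work [Wi].

Since then, Haïssinsky and Lecuire [HL] have shown that every group quasi-isometric to a 3-manifold group is virtually a 3-manifold group. Haïssinsky and Luo [HLu] have classified finitely generated Kleinian groups up to quasi-isometry.

The homeomorphism problem for closed orientable 3-manifolds is decidable [Ku]. Quasi-isometry is undecidable for arbitrary finite presentations (see [ALM, Lemma 6.1]), but that says nothing about 3-manifold groups.

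### New results

**Theorem A.** There is an algorithm that turns a two-counter machine into two triangulated closed orientable Haken 3-manifolds $M,M'$ with the following properties.

- If the machine halts, the universal covers $\tilde M$ and $\tilde M'$ are bilipschitz homeomorphic.
- If it does not halt, $\pi_1M$ and $\pi_1M'$ are not quasi-isometric.

The Seifert pieces of $M$ and $M'$ are products. Their hyperbolic pieces come from one finite list of covers of $\mathbb H^3/\mathrm{PSL}_2(\mathbb Z[i])$, independent of the machine.

**Corollary.** Quasi-isometry of closed 3-manifold groups is undecidable. In particular, there is no complete quasi-isometry invariant that can be computed from a triangulation and compared algorithmically.

The manifolds carry nonpositively curved metrics by [Le]. Seifert pieces are essential to the construction, and we make no claim about the subclass in which every piece is arithmetic hyperbolic.

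**Theorem B.** Two NAH-manifolds have quasi-isometric fundamental groups if and only if they have a common finite cover.

### Method

We use the key idea of [HL]: split canonically, apply rigidity to the pieces, and use Wise's theorem to obtain finite covers of the pieces with *prescribed* peripheral subgroups. In [HL] this freedom makes given pieces fit together. For Theorem A we use it to write a program into the cusp lattices.

A quasi-isometry stretches the fibres of each Seifert piece by a rational number. Five $p$-adic valuations of that number serve as counters, and they must stay bounded.

The use of two nearly identical systems, each able to copy the other, comes from Jančar's work on bisimilarity [J]. The fixed budget in §3 comes from the theory of lossy counter machines [Ma].

## 2. Quoted results

A *piece* of a universal cover is a component of the preimage of a geometric piece.

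**(KL)** [KL, Theorem 1.1]. A quasi-isometry between the universal covers of closed non-geometric Haken manifolds induces an isomorphism of the trees dual to their geometric decompositions. It maps each piece within uniformly bounded Hausdorff distance of the corresponding piece, which has the same type, hyperbolic or Seifert.

Consequently it also respects the separating planes. It induces quasi-isometries between corresponding pieces, in their path metrics, with uniform constants.

**(S)** [Sc]. A quasi-isometry between the neutered spaces of two non-uniform lattices in $\mathrm{Isom}(\mathbb H^3)$ is at bounded distance from an isometry of $\mathbb H^3$. This isometry conjugates the first lattice to a group commensurable with the second.

**(W)** [Wi], in the form of [HL, §5.1]. Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be a torsion-free non-uniform lattice, and let $P_1,\dots,P_k$ represent its conjugacy classes of cusp subgroups. There are finite-index subgroups $P_i^\circ\le P_i$ with the following property. For any finite-index subgroups $P_i'\le P_i^\circ$, some finite-index normal subgroup $\Gamma'\lhd\Gamma$ satisfies $\Gamma'\cap P_i=P_i'$ for all $i$.

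**(N)** [N, Lemma 3.2]. Let $F$ be a compact orientable surface of positive genus. Prescribe a partition of $D$ for each boundary circle. There is a connected $D$-fold cover with these boundary degrees if and only if the total number of parts is congruent to $D\chi(F)$ modulo 2.

## 3. An automaton with a fixed budget

A two-counter machine has counters $x,y$, both initially zero, and finitely many instructions. Each instruction has one of these forms, with $u\in\{x,y\}$:

- increment $u$ and go to $i_1$;
- if $u>0$, decrement $u$ and go to $i_1$; otherwise go to $i_2$;
- halt.

Whether such a machine halts is undecidable [Mi].

Put $J=\{x,y,z,r,t\}$, where $z$ is a clock, $r$ a reserve and $t$ a trash counter. Let $(e_j)$ be the standard basis of $\mathbb Z^J$. For vectors, inequalities and $|\cdot|$ are coordinatewise, and $\|\cdot\|$ is the $\ell^1$-norm.

We define a nondeterministic automaton with a finite state set $Q$ and configurations $(n,X)\in Q\times\mathbb N^J$. Each transition $n\to m$ carries one operation.

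- A **skip** leaves $X$ unchanged.
- A **move** $j\to k$ requires $X_j\ge1$ and replaces $X$ by $X-e_j+e_k$.
- A **test** of $u\in\{x,y\}$ leaves $X$ unchanged if $X_u=0$. Otherwise it *fails* and replaces $X$ by $X-e_u+e_t$. In both cases the new state is $m$.

Every operation preserves $\|X\|$. The transitions are as follows.

1. There are skips $0\to A$ and $A\to B$, and a loop at $A$ moving $t\to r$.
2. There are three loops at $B$, moving $x$, $y$ and $z$ respectively to $r$.
3. There is a skip $B\to T_x$, a test of $x$ from $T_x$ to $T_y$, and a test of $y$ from $T_y$ to the first instruction.
4. Each instruction $i$ is a state, with one transition $i\to i'$ moving $r\to z$. The transitions from $i'$ depend on the instruction:
   - for an increment, a move $r\to u$ leading to $i_1$;
   - for a conditional, a move $u\to r$ leading to $i_1$, and a skip to a new state $i''$, from which a test of $u$ leads to $i_2$;
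   - for halt, a skip to $B$.

No transition enters $0$. Write $\kappa(n)=u$ if a test of $u$ leaves $n$; it is then the only transition leaving $n$. Otherwise write $\kappa(n)=\varnothing$. We set $e_\varnothing=0$.

**Lemma 1.**

(a) If the automaton has an infinite run, from any configuration, then the machine halts.

(b) Suppose the machine halts after $T$ instructions. Call $X\in\mathbb N^J$ *admissible* if $\|X\|=2T+8$ and $X_r\ge8$. Call $(n,X)$ *good* if it starts an infinite run with only admissible vectors and no failed tests. Then $(0,X)$ is good for every admissible $X$.

*Proof.* (a) The loop at $A$ decreases $X_t$, so an infinite run eventually avoids $0$ and $A$. From then on $X_t$ is nondecreasing and bounded, so eventually no test fails.

The run cannot stay at $B$ forever, since the loops there increase $X_r$. It cannot stay among the states of item 4 forever, since $X_z$ would be unbounded. So at some late time it passes the tests at $T_x$ and $T_y$, starts the program with $X_x=X_y=0$, and later returns to $B$. As no test fails, this is a faithful halting computation.

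(b) Empty the other four counters into $r$. Run the program faithfully, which takes at most $2T$ from $r$. Return to $B$ and repeat. ∎

## 4. How commensurations scale cusps

Let $K=\mathbb Q(i)$ and $\mathcal O=\mathbb Z[i]$. Index the primes $3,7,11,19,23$ as $(p_j)_{j\in J}$; they remain prime in $\mathcal O$. Let $v=(v_j):K^*\to\mathbb Z^J$ be the vector of their valuations, and write $p^a=\prod_j p_j^{a_j}$.

A *cusp* is a point $c\in\mathbb P^1(K)$, and $\infty=(1:0)$. Let $w_c\in\mathcal O^2$ be a primitive vector spanning $c$. We normalize it so that the first of its coordinates that is prime to $1+i$ is congruent to $1$ modulo $2$. Since $(\mathcal O/2)^\times=\{1,i\}$, this determines $w_c$ up to sign.

The unipotent maps
$$U_c(\zeta):w\mapsto w+\zeta\det(w_c,w)\,w_c\qquad(\zeta\in\mathbb C)$$
identify the translation group of each horosphere at $c$ with $\mathbb C$. If $g\in\mathrm{GL}_2(K)$ and $gw_c=\mu w_{gc}$, then
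$$gU_c(\zeta)g^{-1}=U_{gc}(\lambda(g,c)\zeta),\qquad \lambda(g,c)=\mu^2/\det g .$$

For $u\in\{x,y\}$, let $\varepsilon_u(c)$ be $1$ if $c\equiv\infty \pmod{p_u}$ and $0$ otherwise. Let $\varepsilon_\varnothing=0$. Given $\kappa\in\{\varnothing,x,y\}$ and $g$, define
$$\Delta(c)=\varepsilon_\kappa(c)-\varepsilon_\kappa(gc),\qquad \psi(c)=v(\lambda(g,c))-\Delta(c)e_\kappa .$$

**Lemma 2.** The function $\psi_j$ is locally constant in the $p_j$-adic topology. There is $d\in\mathbb N^J$ such that $|\psi_j|\le d_j$ and $\psi_j$ takes both values $\pm d_j$.

If $\kappa=u\ne\varnothing$, then $\Delta$ is locally constant in the $p_u$-adic topology. If moreover $d_u\ge1$, some cusp has $\Delta\ne0$ and $|\psi_u|\ge d_u-1$.

*Proof.* Work over the completion at $p_j$. For $w=(w_1,w_2)$ put
$$N(w)=\min\bigl(2v_j(w_1)+\delta,\;2v_j(w_2)\bigr),$$
where $\delta=1$ if $j=\kappa$ and $\delta=0$ otherwise. Then $N(w_c)=\delta\,\varepsilon_\kappa(c)$. Hence, for any $w$ spanning $c$,
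$$\psi_j(c)=N(gw)-N(w)-v_j(\det g).$$
This is locally constant, and so is $\Delta$ by its definition.

Let $B_j$ be the group of matrices preserving $N$. For $\delta=0$ it is the integral general linear group. For $\delta=1$ it is the Iwahori subgroup, consisting of the integral invertible matrices that fix $\infty$ modulo $p_j$.

By the Cartan and Iwahori–Bruhat decompositions, $g=h_1Dh_2$, where $D=\mathrm{diag}(D_1,D_2)$, $h_2\in B_j$, and $h_1$ increases $N$ by the constant $v_j(\det h_1)$. For the antidiagonal Iwahori double cosets, use the map $(w_1,w_2)\mapsto(w_2,p_jw_1)$, which increases $N$ by $1$.

So $\psi_j$ has the same range for $g$ as for $D$. Put $k=v_j(D_1/D_2)$ and $q=2v_j(w_2/w_1)-\delta$. For $D$ we have
$$\psi_j=\min(k,q-k)-\min(0,q).$$
This varies monotonically between $-k$ and $k$, so $d_j=|k|$. If $\delta=1$ and $k\ne0$, then $q$ runs through the odd integers and the value $|k|-1$ is also attained. All these values are attained at cusps, by density.

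Finally, when $\kappa=u$, the definitions give
$$\psi_u(c)\equiv v_u(\det g)+\Delta(c)\pmod 2. \tag{1}$$
Therefore one of the two values $d_u$, $d_u-1$ forces $\Delta\ne0$. ∎

**Lemma 3.** Given $\kappa$, a cusp $c_0$ and $\chi\in\mathbb Z^J$, there is $g\in\mathrm{GL}_2(K)$ fixing $c_0$ such that $\psi(c_0)=\chi$ and, for every cusp $c$,

- $gc\equiv c\pmod{1+i}$ and $\lambda(g,c)=p^{v(\lambda(g,c))}$;
- $|\psi(c)|\le|\chi|-|\Delta(c)|e_\kappa$.

*Proof.* Choose $\gamma\in\mathrm{SL}_2(\mathcal O)$ with first column $w_{c_0}$. If $\kappa=u\neq\varnothing$, arrange that one column represents $\infty$ modulo $p_u$, by adding a multiple of the first column to the second. Put
$$g=\gamma\,\mathrm{diag}(p^\chi,1)\,\gamma^{-1}.$$
Then $gc_0=c_0$ and $\lambda(g,c_0)=p^\chi$, so $\psi(c_0)=\chi$.

The matrix $g$ is invertible over $\mathcal O[1/\prod p_j]$ and congruent to the identity modulo $2$. So $gw_c=\pm p^aw_{gc}$ for some $a$, which gives the first assertion.

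For each $j$, either $\gamma$ or $\gamma$ with its columns exchanged lies in $B_j$. The preceding proof therefore gives $d=|\chi|$. If $\Delta(c)\ne0$, then (1) gives $\psi_u(c)\not\equiv\chi_u \pmod 2$, so $|\psi_u(c)|\le|\chi_u|-1$. ∎

## 5. The manifolds

### Two directed graphs

A *node* is a pair $(\kappa,m)\in\{\varnothing,x,y\}\times Q$; we call $\kappa$ its *kind*. An *arc* consists of a source node, a label $n\in Q$, a target node of kind $\kappa(n)$, and two vectors $a,b\in\mathbb Z^J$.

For every source and every label $n$, consider the following arcs.

- The **challenge** has target $(\kappa(n),0)$ and $a=b=0$.
- Each transition $n\to m$ gives **transition arcs** with target $(\kappa(n),m)$. A move $j\to k$ gives three, with $a\in\{0,e_j,-e_j\}$ and $b=e_k$. A skip or test gives one, with $a=b=0$.
- There is one **auxiliary arc** for every target of kind $\kappa(n)$ and all $a,b$ with $\|a\|\le1$ and $3\le\|b\|\le5$.

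The graph $\mathcal G$ has all these arcs, except that for $m\ne0$ the challenge labelled $m$ is omitted at each source $(\kappa,m)$.

The graph $\mathcal G'$ is obtained from $\mathcal G$ by also deleting every challenge labelled $0$.

Both graphs are connected, thanks to the auxiliary arcs.

### Hyperbolic pieces

Call a cusp $c$ an *entrance* if $c\equiv\infty\pmod{1+i}$, and an *exit* otherwise. For an arc $\alpha$ with data $n,a,b$, and with $\kappa=\kappa(n)$, put
$$
\ell_\alpha(c)=\begin{cases}
a-\varepsilon_\kappa(c)e_\kappa&\text{if $c$ is an entrance},\\
b-\varepsilon_\kappa(c)e_\kappa+\varepsilon_\kappa(c)e_t&\text{if $c$ is an exit}.
\end{cases}
$$

Let $\Gamma<\mathrm{SL}_2(\mathcal O)$ be the principal congruence subgroup of level $2\prod p_j$. It is torsion-free and embeds in $\mathrm{PSL}_2(\mathbb C)$. It preserves every $\ell_\alpha$, and $\lambda(\gamma,c)=1$ for $\gamma\in\Gamma$.

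The functions $\ell_\alpha$ belong to a finite set that does not depend on the machine. By (W), for a sufficiently divisible positive integer $E$ there are finite-index subgroups $\Gamma_\alpha\lhd\Gamma$ with
$$\mathrm{Stab}_{\Gamma_\alpha}(c)=U_c\bigl(E\,p^{\ell_\alpha(c)}\mathcal O\bigr)\quad\text{for every cusp }c .$$
We choose $\Gamma_\alpha$ to depend only on $\ell_\alpha$. Let $Y_\alpha$ be the compact manifold obtained by truncating the cusps of $\mathbb H^3/\Gamma_\alpha$.

Choose Gaussian primes $\pi_*$ and $\pi_n$, for $n\in Q$, whose norms are distinct rational primes congruent to $1$ modulo $4$. Let $\theta_n(c)$ be $1$, $\pi_*$ or $\pi_n$ according as $c\equiv\infty$, $0$ or $1$ modulo $1+i$. Then
$$f_\alpha(c)=E\,p^{\ell_\alpha(c)}\,\theta_n(c)$$
is a primitive vector of the cusp lattice at $c$. It defines an oriented slope on each boundary torus of $Y_\alpha$.

### Gluing

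To build $M$, take a copy of $Y_\alpha$ for each arc of $\mathcal G$. For each node $\sigma$ take $S_\sigma=F_\sigma\times S^1$, where $F_\sigma$ is an oriented surface of genus 2 with the number of boundary circles required below.

Glue the entrance tori of $Y_\alpha$ to the piece of its source, and the exit tori to the piece of its target. Use orientation-reversing affine maps that send $f_\alpha(c)$ to the oriented fibre.

Build $M'$ from $\mathcal G'$ in the same way, with Seifert pieces $S'_\sigma$.

The results are closed, connected, orientable Haken manifolds, and these are their geometric decompositions. Triangulations of the finitely many $Y_\alpha$, with their boundary markings, can be fixed once and for all. So triangulations of $M$ and $M'$ are computable from the machine.

The *type* of a piece of $\tilde M$ or $\tilde M'$ is its node or arc.

### The basic formula

Let $\alpha\in\mathcal G$ and $\alpha'\in\mathcal G'$ have the same label $n$, with vectors $a,b$ and $a',b'$. Let $g\in\mathrm{GL}_2(K)$ preserve the residues of cusps modulo $1+i$. Define
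$$\varphi(c)=v(\lambda(g,c))+\ell_\alpha(c)-\ell_{\alpha'}(gc).$$
With $\psi$ and $\Delta$ taken for $\kappa=\kappa(n)$, this reads
$$
\varphi(c)=\begin{cases}
\psi(c)+a-a'&\text{if $c$ is an entrance},\\
\psi(c)+b-b'+\Delta(c)e_t&\text{if $c$ is an exit}.
\end{cases}\tag{2}
$$

## 6. A quasi-isometry forces the machine to halt

Let $f:\tilde M\to\tilde M'$ be a quasi-isometry. By (KL) it matches pieces with pieces.

**Lemma 4.** There is a bounded function $S\mapsto\varphi(S)\in\mathbb Z^J$ on the Seifert pieces of $\tilde M$ with the following property.

Let a hyperbolic piece $Y$ of type $\alpha$ be matched with one of type $\alpha'$. Then $\alpha$ and $\alpha'$ have the same label. After possibly reindexing the boundary planes of $Y$ by $c\mapsto\bar c$, there is $g\in\mathrm{GL}_2(K)$ such that:

- $g$ preserves residues modulo $1+i$;
- the plane at $c$ is matched with the plane at $gc$;
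- the Seifert piece $S_c$ adjacent to $Y$ at $c$ has $\varphi(S_c)=\varphi(c)$, as given by (2).

*Proof.* By (S), $f|_Y$ is at bounded distance from an isometry commensurating $\mathrm{PSL}_2(\mathcal O)$. This isometry permutes the cusps. So it is given by some $g\in\mathrm{GL}_2(K)$, possibly preceded by complex conjugation.

In the latter case we reindex by $c\mapsto\bar c$. This preserves entrances, exits, $\ell_\alpha$ and $\theta_n$. On the plane at $c$, the map $f$ is then at bounded distance from an affine map with linear part $\zeta\mapsto\lambda(g,c)\zeta$ or $\zeta\mapsto\pm\lambda(g,c)\bar\zeta$.

*Fibres.* Take fibres in two distinct boundary planes of a Seifert piece $S$, parametrized by height. They stay at bounded distance from each other. Their images under the affine maps just found are parametrized straight lines in distinct boundary planes of $\tilde F'\times\mathbb R$, again at bounded distance from each other.

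Distinct boundary lines of $\tilde F'$ diverge. So both images are vertical and have the same velocity. Thus there is one nonzero real number $s(S)$ such that, on every boundary plane of $S$, the linear part sends the fibre vector to $s(S)$ times the fibre vector. The uniform constants in (KL) bound $|s(S)|$ above and away from zero.

Let $n'$ be the label of $\alpha'$. We have shown that
$$s(S_c)\,f_{\alpha'}(gc)=\lambda(g,c)f_\alpha(c)\quad\text{or}\quad\pm\lambda(g,c)\overline{f_\alpha(c)}. \tag{3}$$
Hence $s(S)\in K\cap\mathbb R=\mathbb Q$. Put $\varphi(S)=v(s(S))$.

*Labels.* Take norms in (3) and work in $\mathbb Q^*/\mathbb Q^{*2}$. Let $\nu$, $\nu_*$, $\nu_n$ be the classes of the norms of $\det g$, $\pi_*$, $\pi_n$. Since $g$ permutes the cusps,
$$\nu\cdot\{1,\nu_*,\nu_n\}=\{1,\nu_*,\nu_{n'}\}.$$
Multiplying the three elements on each side gives $\nu=\nu_n\nu_{n'}$. But also $\nu\in\{1,\nu_*,\nu_{n'}\}$. So $n=n'$ and $\nu=1$, and $g$ preserves residues modulo $1+i$. Applying $v$ to (3) gives $\varphi(S_c)=\varphi(c)$.

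*Boundedness.* By (3), $|\lambda(g,c)|$ is bounded independently of $Y$ and $c$. Rescale $g$ and write it in Smith normal form $\gamma_1\,\mathrm{diag}(1,D)\,\gamma_2$, with $\gamma_1,\gamma_2\in\mathrm{GL}_2(\mathcal O)$ and $D\in\mathcal O$.

At some cusp $|\lambda|=|D|$, so $|D|$ is uniformly bounded. At every cusp $\mu$ divides $D$, so $|v(\lambda)|\le v(D)$. Hence $\varphi$ is bounded. ∎

**Proposition 5.** If $\pi_1M$ and $\pi_1M'$ are quasi-isometric, the machine halts.

*Proof.* Define a *stage* to be a pair $(S,n)$ with these two properties:

- $S$ is a Seifert piece of $\tilde M$ whose type has the form $(\kappa,0)$;
- in $\mathcal G'$, no challenge labelled $n$ leaves the type of the piece matched with $S$.

For every such $S$, the pair $(S,0)$ is a stage. We construct an infinite sequence of stages.

Given a stage $(S,n)$, put $X=|\varphi(S)|$. In $\mathcal G$, all challenges leave $(\kappa,0)$. So $S$ is adjacent, at an entrance $c_0$, to a hyperbolic piece whose type is the challenge labelled $n$. This arc has $a=b=0$.

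By Lemma 4 it is matched with an arc $\alpha'$ labelled $n$, leaving the type of the piece matched with $S$. So $\alpha'$ is a transition arc or an auxiliary arc. Let $g$ be as in Lemma 4 and $d$ as in Lemma 2. Formula (2) at $c_0$ gives
$$d\ge|\varphi(S)+a'|. \tag{4}$$

By weak approximation, the positions of a cusp at the primes $p_j$ and $1+i$ can be prescribed independently, to any precision. Hence there is an exit $c$ with
$$|\varphi(c)|=d+|\Delta(c)e_t-b'|. \tag{5}$$
To see this, choose $\psi_j(c)=\pm d_j$ with the sign of the $j$-th coordinate of $\Delta(c)e_t-b'$. If $\kappa(n)\neq\varnothing$, make the choice for $j=\kappa(n)$ first. That coordinate does not involve $\Delta(c)$, and the choice of a $p_j$-adic position determines $\Delta(c)$.

We now pick an exit $c$ and put $X^+=|\varphi(c)|$. The piece $S_c$ has type $(\kappa(n),0)$.

- **Auxiliary arc.** Use (5). By (4), $\|X^+\|\ge\|X\|-\|a'\|+\|b'\|-1\ge\|X\|+1$.
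- **Move $j\to k$.** Use (5). Then $X^+\ge\max(X-e_j,0)+e_k$.
- **Skip, or test of $u$ with $X_u=0$.** Use (5). Then $X^+\ge X$.
- **Test of $u$ with $X_u\ge1$.** Here $d\ge X$. By Lemma 2, choose the $p_u$-adic position so that $\Delta(c)\ne0$ and $|\psi_u(c)|\ge d_u-1$. Choose the other positions as for (5). Then $X^+\ge X-e_u+e_t$.

In the first case, the next stage is $(S_c,0)$. In the others, $\alpha'$ comes from a transition $n\to m$, and the next stage is $(S_c,m)$. This is a stage because $S_c$ is matched with a piece of type $(\kappa(n),m)$.

Along this sequence $\|X\|$ never decreases, and by Lemma 4 it is bounded. So it is eventually constant. From then on no auxiliary arc occurs, every move $j\to k$ has $X_j\ge1$, and all the lower bounds for $X^+$ are equalities.

The pairs $(n,X)$ then form an infinite run of the automaton. Lemma 1(a) shows that the machine halts. ∎

## 7. Maps between Seifert pieces

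The converse needs a version of the flexibility results of [BN1] and [CM], with prescribed affine maps on the boundary. The proof uses non-amenability in the manner of [Wh].

Let $F,F'$ be compact oriented surfaces of genus at least 2, with nonempty boundary. Parametrize each boundary circle by $\mathbb R/\mathbb Z$, compatibly with its orientation. Each boundary plane of $\tilde F\times\mathbb R$ or $\tilde F'\times\mathbb R$ then has coordinates $(\xi,\eta)$, defined up to translation.

**Lemma 6.** Let $s>0$ and let $R$ be a finite set. For each $\rho\in R$, fix boundary circles $C_\rho\subset F$ and $C'_\rho\subset F'$, and a linear map
$$A_\rho(\xi,\eta)=(k_\rho\xi,\;h_\rho\xi+s\eta),\qquad k_\rho\in\mathbb Q_{>0},\ h_\rho\in\mathbb R.$$
Assume that every boundary circle of $F$ and of $F'$ occurs.

Then there are a bilipschitz homeomorphism $\Phi:\tilde F\times\mathbb R\to\tilde F'\times\mathbb R$ and a colouring of the boundary planes of the domain by $R$, using every colour, with this property. A plane of colour $\rho$ lies over $C_\rho$, and $\Phi$ maps it affinely, with linear part $A_\rho$, to a plane over $C'_\rho$.

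*Proof.* **Finite covers.** Write $k_\rho=q'_\rho/q_\rho$ with positive integers $q_\rho,q'_\rho$. Let $n_C$ be the number of $\rho$ with $C_\rho=C$. Choose $D$ divisible by every $4n_{C_\rho}q_\rho$.

By (N) there is a connected $D$-fold cover $F_1\to F$ whose boundary consists, for each $\rho$, of $D/(n_{C_\rho}q_\rho)$ circles of degree $q_\rho$ over $C_\rho$. Give these circles the colour $\rho$ and reparametrize them by $\mathbb R/\mathbb Z$ at constant speed.

The Euler characteristic of $F_1$ and its number of circles of each colour are divisible by 4. So its genus is odd, hence at least 3. Construct $F_1'$ in the same way, using the $q'_\rho$.

**Infinite covers.** Cut $F_1$ along two disjoint curves whose union does not separate. The cover $F_\infty$ dual to these curves is a union of compact blocks arranged along the 4-regular tree.

The *content* of a block is the vector recording its genus and its number of boundary circles of each colour. All blocks of $F_\infty$ have the same content $\mathbf m$. Likewise the blocks of $F'_\infty$ have a content $\mathbf m'$. All entries are positive, and $\mathbf m\equiv\mathbf m'\pmod2$.

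We can recut $F_\infty$ so as to increase any one entry of $\mathbf m$ by 2. Fix an end of the tree, so that each block has one outgoing and three incoming cutting circles. Use one new circle to cut off from each block a subsurface containing its outgoing circle and either one handle or one boundary circle of the chosen colour. Attach that subsurface to the next block.

Each block loses one unit and gains three. The dual tree is unchanged. If we make the choices according to the isometry type of the block and its outgoing circle, there remain finitely many isometry types of blocks, with their boundary parametrizations.

After finitely many recuttings of both surfaces, the contents agree. Choose an isomorphism of the dual trees. By the classification of surfaces, corresponding blocks are related by orientation-preserving diffeomorphisms that respect the colours, the parametrizations of coloured circles, and the matching of cutting circles. On each parametrized cutting circle we prescribe the map $\xi\mapsto\pm\xi$, with the sign dictated by orientation.

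Finitely many such diffeomorphisms suffice. They therefore combine to a bilipschitz homeomorphism $F_\infty\to F'_\infty$. Its lift $H:\tilde F\to\tilde F'$ is affine with slope $k_\rho$ on each boundary line of colour $\rho$.

**Shears.** Return to the original blocks of $F_\infty$. We want a bounded closed 1-form equal to $h_\rho\,d\xi$ on each circle of colour $\rho$.

Let $\Pi$ be the sum of the required periods in one block. Prescribe the period $-\Pi/2$ on each incoming circle and $\Pi/2$ on the outgoing circle, using boundary orientations. The periods of each block then sum to zero, and they are compatible across cutting circles.

So each block carries a closed form with these periods, standard near its boundary. Finitely many such forms suffice, and they glue to a bounded closed form. Its primitive $\tau$ on $\tilde F$ is Lipschitz. Take $\Phi(q,\eta)=(H(q),\,s\eta+\tau(q))$. ∎

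## 8. Halting gives a bilipschitz homeomorphism

Assume that the machine halts, and use the terminology of Lemma 1(b).

A *position* is a triple $(\sigma,\sigma',\varphi)$ of two nodes and a vector in $\mathbb Z^J$. It is *safe* if there is an admissible $X\ge|\varphi|$ for which one of the following holds:

- **(I)** $\sigma=\sigma'$;
- **(II)** $\sigma=(\kappa,0)$ and $\sigma'=(\kappa,m)$ with $m\ne0$, the configuration $(m,X)$ is good, and $X_\kappa=0$ if $\kappa\ne\varnothing$.

There are finitely many safe positions.

A *model* is a triple $(\alpha,\alpha',g)$, where $\alpha\in\mathcal G$ and $\alpha'\in\mathcal G'$ have the same label $n$, and $g$ is a matrix given by Lemma 3 for $\kappa=\kappa(n)$.

A model assigns a position to each cusp $c$. Its nodes are the sources of $\alpha,\alpha'$ if $c$ is an entrance, and their targets if $c$ is an exit. Its vector is $\varphi(c)$. The model is *safe* if all these positions are safe.

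**Lemma 7.** Let $(\sigma,\sigma',\varphi)$ be a safe position, and let $T$ be a boundary torus of $S_\sigma$ or of $S'_{\sigma'}$. Then there are a safe model $(\alpha,\alpha',g)$ and a cusp $c_0=gc_0$ with position $(\sigma,\sigma',\varphi)$, such that $T$ is the torus at $c_0$ of $Y_\alpha$ or of $Y_{\alpha'}$, respectively.

*Proof.* Let $X$ witness that the position is safe. The torus $T$ determines one of the two arcs, with label $n$ say, and we choose a cusp $c_0$ over $T$. We must choose the other arc.

Having done so, we apply Lemma 3 with $\chi=\varphi-(a-a')$ if $c_0$ is an entrance, and $\chi=\varphi-(b-b')$ if it is an exit. By (2), this gives $\varphi(c_0)=\varphi$.

In every case below, $|\chi|\le X$. So by Lemma 3 the vector
$$X^c=X+|\Delta(c)|\,(e_t-e_{\kappa(n)})$$
is nonnegative, hence admissible, for every cusp $c$.

**Case 1: $c_0$ is an entrance, and the given arc can be copied.** By this we mean that the other graph has an arc, leaving the other node, with the same label, target and vectors. Choose that arc, so that $\chi=\varphi$.

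At entrances, the nodes are $\sigma,\sigma'$ and $|\varphi(c)|\le X$. At exits, the nodes are equal and $|\varphi(c)|\le X^c$. All these positions are safe.

**Case 2: $c_0$ is an entrance, and the given arc cannot be copied.** By the definitions of $\mathcal G$ and $\mathcal G'$, the arc is a challenge in $\mathcal G$. Moreover, either $n=0$, or the position has form (II) and $n=m$. In both cases $(n,X)$ is good.

Let $(n,X)\to(n^+,X^+)$ be the first step of a run witnessing this. Then $(n^+,X^+)$ is good and $n^+\ne0$. Let $\alpha'$ be a transition arc for this step, with source $\sigma'$. If the step is a move $j\to k$, take $a'=-\mathrm{sgn}(\varphi_j)e_j$.

We have $|\chi|+|a'|=|\varphi|$. So entrances have nodes $\sigma,\sigma'$ and $|\varphi(c)|\le X$, and they are safe.

Exits have nodes $(\kappa(n),0)$ and $(\kappa(n),n^+)$. We check (II) with the vector $X^+$.

- For a skip, $|\varphi(c)|\le X=X^+$.
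- For a move $j\to k$, we have $X_j\ge1$, so $|\varphi(c)|\le|\chi|+e_k\le X-e_j+e_k=X^+$.
- For a test of $u$, we have $X_u=0$, so $\chi_u=0$. Lemma 3 then forces $\Delta\equiv0$. Thus $|\varphi(c)|\le X=X^+$, and $X^+_u=0$.

**Case 3: $c_0$ is an exit.** Both $\sigma$ and $\sigma'$ have kind $\kappa(n)$. In the other graph, choose an auxiliary arc whose target is the other node and which has the same source, label and vector $a$ as the given arc. Its second vector is determined by $\beta=b-b'$, chosen as follows.

- If the given arc is auxiliary, take $\beta=0$.
- Otherwise take $\beta=\pm4e_r$, with $\beta_r\varphi_r\ge0$. The given second vector has norm at most 1, so the new one has norm between 3 and 5, as required.

Now $\chi=\varphi-\beta$, and $|\chi|+|\beta|\le X$. Indeed, the $r$-th coordinate of the left side is at most $\max(|\varphi_r|,8)\le X_r$.

At entrances, the nodes are equal and $|\varphi(c)|\le X$, so they are safe. At exits, the nodes are $\sigma,\sigma'$ and $|\varphi(c)|\le X^c$. In form (I) this suffices. In form (II), either $\kappa(n)=\varnothing$ or $X_{\kappa(n)}=0$. Either way $\Delta\equiv0$, so $X^c=X$ and the exits are safe. ∎

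**Proposition 8.** If the machine halts, $\tilde M$ and $\tilde M'$ are bilipschitz homeomorphic.

*Proof.* Choose one model by Lemma 7 for each safe position and each torus $T$. This is a finite collection of safe models.

*Hyperbolic maps.* For each chosen model, $g$ induces an isometry between finite covers of $\mathbb H^3/\Gamma_\alpha$ and $\mathbb H^3/\Gamma_{\alpha'}$. Adjust it in the cusp collars, along geodesics orthogonal to the horospheres, so that it respects the truncations. Lifting gives a bilipschitz homeomorphism $\tilde Y_\alpha\to\tilde Y_{\alpha'}$. On the plane at $c$ it is affine, with linear part $\lambda(g,c)$.

A *port* is a chosen model together with an orbit of cusps under $\Gamma_\alpha\cap g^{-1}\Gamma_{\alpha'}g$. There are finitely many ports. Each determines:

- a safe position $(\sigma,\sigma',\varphi)$;
- a torus in $\partial S_\sigma$ and a torus in $\partial S'_{\sigma'}$;
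- an orientation-preserving rational linear map between the first homology groups of these tori.

By Lemma 3, $\lambda(g,c)f_\alpha(c)=p^{\varphi}f_{\alpha'}(gc)$. So in the coordinates of the Seifert pieces, this linear map has the form required by Lemma 6, with $s=p^\varphi$.

*Seifert maps.* For each safe position, apply Lemma 6 to the set of *all* ports with that position. By Lemma 7, every boundary circle of both base surfaces occurs. We obtain a bilipschitz homeomorphism $\tilde S_\sigma\to\tilde S'_{\sigma'}$ whose boundary planes are coloured by these ports, and each port is used.

*Assembly.* We now have finitely many maps between pieces. Each of their boundary planes carries a port. Each port is carried both by a plane of a hyperbolic map and by a plane of a Seifert map.

Start with one Seifert map and extend outwards along the dual tree. Suppose that a plane $P\subset\tilde M$ has been mapped to $P'\subset\tilde M'$ with port $\rho$. On the far side of $P$, use the map of the other sort that carries $\rho$. Compose it with deck transformations so that its chosen plane becomes $P$ and the image of that plane becomes $P'$. This is possible because the port records the two tori covered.

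The two affine maps $P\to P'$ have the same linear part, so they differ by a translation. After composing the new map with a deck transformation stabilizing $P'$, this translation is uniformly bounded. Absorb it by a shear in a collar of $P'$ in the new piece.

The resulting map of dual trees is bijective on every link, hence is an isomorphism. So we obtain a homeomorphism $\tilde M\to\tilde M'$. It is uniformly bilipschitz on the pieces, and therefore bilipschitz. ∎

Propositions 5 and 8 prove Theorem A. The Corollary follows from the Švarc–Milnor lemma and the undecidability of halting. ∎

## 9. Proof of Theorem B

Commensurable groups are quasi-isometric. For the converse we combine (W) with a counting argument in the style of Leighton's theorem; compare [Sh] and [SW].

Let $M,M'$ be NAH-manifolds with quasi-isometric groups, with affine gluing maps. By [BN2, §§3–4], for suitable orientations they map onto a common balanced NAH-graph. Explicitly, this provides the following data.

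- There are finitely many orientable cusped hyperbolic orbifolds $O_v$. Each piece of $M$ or $M'$ has a specified covering map to one of them, and each $O_v$ is covered by pieces of both manifolds.
- Each cusp $C$ of an $O_v$ has a translation lattice $L_C$ and a finite rotation group $F_C$. The cusps covered by sides of decomposition tori are not covered by boundary tori of $M$ or $M'$. They are paired by an involution $C\mapsto\bar C$, possibly with fixed points.
- There are isomorphisms $l_C:L_C\otimes\mathbb Q\to L_{\bar C}\otimes\mathbb Q$ with $l_CF_C=F_{\bar C}l_C$. If one side of a decomposition torus covers $C$, then the other covers $\bar C$, and the linear part of the gluing lies in $l_CF_C$.
- The product of the $|\det l_C|$ around every cycle is 1. Equivalently, there are positive integers $\omega_v$ with $\omega_v=|\det l_C|\,\omega_w$ whenever $C\subset O_v$ and $\bar C\subset O_w$.

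For each pair of pieces $Y\subset M$ and $Y'\subset M'$ over the same $O_v$, take $\omega_v$ copies of the orbifold fibre product $Y\times_{O_v}Y'$. This is a possibly disconnected finite cover of both $Y$ and $Y'$. Let $Z$ be the disjoint union of all these covers.

Let $T\subset M$ and $T'\subset M'$ be co-oriented decomposition tori whose back sides cover the same cusp $C\subset O_v$. Their front sides cover $\bar C\subset O_w$. The tori of $\partial Z$ over the two back sides form $\omega_v$ copies of $T\times_CT'$.

Each such torus induces a linear map $A:H_1(T;\mathbb Q)\to H_1(T';\mathbb Q)$. Identify $H_1(T;\mathbb Z)$ and $H_1(T';\mathbb Z)$ with sublattices of $L_C$. The maps $A$ that occur are then exactly the elements of $F_C$.

The sheets of $T\times_CT'$ over $T$ correspond to the cosets of $\pi_1T'$ in the orbifold group of $C$, and $A$ is the rotational part of the coset. So the tori with a given $A$ have total degree
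$$\omega_v\,[L_C:H_1(T';\mathbb Z)]$$
over $T$.

On the front sides the same maps $A$ occur, because $l_CF_C=F_{\bar C}l_C$. There the total degree for each $A$ is
$$\omega_w\,|\det l_C|\,[L_C:H_1(T';\mathbb Z)],$$
which is the same number.

By (W), for a sufficiently divisible $k$, every component of $Z$ has a finite cover in which each torus over a torus $T$ of $M$ corresponds to the lattice $kH_1(T;\mathbb Z)$. Take copies of these covers so that all components of $Z$ are covered with the same total degree.

Every boundary torus now has degree $k^2$ over its image in $M$. Hence, for each triple $(T,T',A)$, there are equally many back and front tori. Glue them in pairs by isomorphisms of covers of $T$. The result is a finite cover $\hat M$ of $M$.

Each piece of $\hat M$ also covers a piece of $M'$. On each gluing torus, the two maps to $T'$ are affine with the same linear part, so they differ by a translation. An isotopy in a collar makes them agree. Thus $\hat M$ also covers $M'$, and any component of $\hat M$ is a common finite cover. ∎

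## References

[ALM] G. Arzhantseva, J.-F. Lafont, A. Minasyan, *Isomorphism versus commensurability for a class of finitely presented groups*, arXiv:1109.2225.

[BN1] J. Behrstock, W. Neumann, *Quasi-isometric classification of graph manifold groups*, Duke Math. J. 141 (2008).

[BN2] J. Behrstock, W. Neumann, *Quasi-isometric classification of non-geometric 3-manifold groups*, J. reine angew. Math. 669 (2012); arXiv:1001.0212.

[CM] C. Cashen, A. Martin, *Quasi-isometries between groups with two-ended splittings*, Math. Proc. Cambridge Philos. Soc. 162 (2017).

[HL] P. Haïssinsky, C. Lecuire, *Quasi-isometric rigidity of three-manifold groups*, arXiv:2005.06813.

[HLu] P. Haïssinsky, Y. Luo, *Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups*, arXiv:2608.12287.

[J] P. Jančar, *Undecidability of bisimilarity for Petri nets and some related problems*, Theoret. Comput. Sci. 148 (1995).

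[KL] M. Kapovich, B. Leeb, *Quasi-isometries preserve the geometric decomposition of Haken manifolds*, Invent. Math. 128 (1997).

[Ku] G. Kuperberg, *Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization*, Pacific J. Math. 301 (2019).

[Le] B. Leeb, *3-manifolds with(out) metrics of nonpositive curvature*, Invent. Math. 122 (1995).

[Ma] R. Mayr, *Undecidable problems in unreliable computations*, Theoret. Comput. Sci. 297 (2003).

[Mi] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.

[N] W. Neumann, *Immersed and virtually embedded $\pi_1$-injective surfaces in graph manifolds*, Algebr. Geom. Topol. 1 (2001), 411–426.

[Sc] R. Schwartz, *The quasi-isometry classification of rank one lattices*, Publ. Math. IHÉS 82 (1995).

[Sh] S. Shepherd, *Two generalisations of Leighton's theorem*, with an appendix by G. Gardam and D. Woodhouse, arXiv:1908.00830.

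[SW] S. Shepherd, D. Woodhouse, *Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups*, arXiv:2007.10034.

[Wh] K. Whyte, *Amenability, bilipschitz equivalence, and the von Neumann conjecture*, Duke Math. J. 99 (1999).

[Wi] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Studies 209, Princeton University Press, 2021.
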